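\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Ph}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CH}{\mathcal H}
\newcommand{\CW}{\mathcal W}
\newcommand{\CN}{\mathcal N}
\newcommand{\bD}{\mathbf D}
\newcommand{\bA}{\mathbf A}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Iw}{\mathrm{Iw}}

\newtheorem*{definition}{Definition}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{theoremI}{Theorem I}
\newtheorem*{theoremII}{Theorem II}
\newtheorem*{theoremIII}{Theorem III}

\begin{document}
\title[Simple zeros of $p$-adic $L$-functions]
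{Simple zeros of $p$-adic $L$-functions and $p$-adic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23, 11F67, 11F80, 11S25}

\begin{abstract}
We prove that the $p$-adic $L$-function of a modular form of finite positive
slope has infinitely many zeros, and that all but finitely many of them are
simple. For odd $p$, it follows that the $p$-adic height pairing on the
associated Selmer groups is non-degenerate for all but finitely many
cyclotomic twists. Both results come from a local theorem on Mellin transforms
of sections of $(\Ph,\Gamma)$-modules.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Zeros of $p$-adic $L$-functions}
\subsubsection{}
Let $p$ be a prime and let $E$ be a finite extension of $\Qp$, with ring of
integers $\CO$ and uniformizer $\varpi$. We normalize the valuation by $v(p)=1$
and put $|x|=p^{-v(x)}$. Identify $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)$ with
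$\Zp^*$. Put $q=p^c$, where $c=1$ if $p$ is odd and $c=2$ if $p=2$. For
$n\geqslant 0$, the element $\g_n=\exp(qp^n)$ generates $\Gamma_n=1+qp^n\Zp$
topologically.

The space $\CW$ of continuous characters $\kappa$ of $\Gamma$ is a finite union
of open unit discs, each with the coordinate $X=\kappa(\g_0)-1$. If $L\neq 0$ is
an analytic function on such a disc and $s>0$, we write $Z_L(s)$ for the number
of zeros $x$ of $L$ with $v(x)\geqslant s$, counted with multiplicity. The
notation $F(s)\asymp G(s)$ means that $F/G$ lies between two positive constants
as $s\to 0^+$.

\subsubsection{}\label{setting}
Let $f=\sum a_ne^{2\pi inz}$ be a newform of weight $k\geqslant 2$, level $N$ and
character $\epsilon$. We allow $p\mid N$, in which case $\epsilon(p)=0$. Let
$V_f$ be its cohomological $p$-adic representation. Fix a nonzero root $\alpha$
of $Y^2-a_pY+\epsilon(p)p^{k-1}$, take $E$ to contain $\alpha$ and all $a_n$, and
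put $h=v(\alpha)$.

If $h<k-1$, let $L_p(f,\alpha)$ be the $p$-adic $L$-function of Amice--V\'elu and
Vi\v sik (see \cite{MTT}). If $h=k-1$, we assume that $V_f|_{G_{\Qp}}$ is not a
sum of two characters, and we define $L_p(f,\alpha)$ by means of Kato's zeta
element, as in \cite{LZ}. In both cases it is an analytic function on $\CW$.

\subsubsection{}
If $h=0$, the function $L_p(f,\alpha)$ is bounded and has finitely many zeros.
If $h>0$, it is conjectured to have infinitely many. The conjecture is recalled
in \cite{Bel}, and cases of it are proved there and in \cite{Pol}. In weight two
there is further information. Perrin-Riou \cite{PR} studied the growth
invariants of supersingular elliptic curves, Loeffler and Zerbes \cite{LZ}
computed Newton polygons at critical slope, and Sprung \cite{Sp} proved
Greenberg's conjecture that the two supersingular $L$-functions have finitely
many common zeros. We know of no earlier general result on the multiplicities
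of the zeros. Our main result is the following (see
Section~\ref{subsection forms}).

\begin{theoremI}
Let $(f,\alpha)$ be as in \ref{setting}, with $h>0$, and let $L$ be the
restriction of $L_p(f,\alpha)$ to any disc of $\CW$. Then

i) $Z_L(s)\asymp 1/s$. In particular, $L$ has infinitely many zeros.

ii) All but finitely many zeros of $L$ are simple.
\end{theoremI}

\subsection{$p$-adic heights and semisimplicity}
\subsubsection{}
Greenberg conjectured that $\Gamma$ acts semisimply on the dual Selmer group,
tensored with $\Qp$, of an ordinary elliptic curve over the cyclotomic tower
(\cite{GrR}, Conjecture~1.12). At the trivial character, this amounts to the
non-degeneracy of the $p$-adic height on the Selmer group. In Nekov\'a\v r's
formalism \cite{Ne}, the height is a Bockstein map followed by duality, so the
same equivalence holds at every character.

For positive slope, the Selmer module is a coherent sheaf on $\CW$, defined by
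Pottharst \cite{Pot}, and the height pairing was constructed by Benois
\cite{Ben}. The support of the sheaf can now be infinite, so semisimplicity
becomes a non-degeneracy statement for infinitely many pairings. We prove all
but finitely many of these statements.

Put $V=V_f^*$. The root $\alpha$ determines a rank one submodule $\bD^+$ of the
$(\Ph,\Gamma)$-module of $V$ over the Robba ring. For $\kappa\in\CW$, write
$V_\kappa$ and $\bD^+_\kappa$ for the twists by $\kappa^{-1}$, and
$H^i(V_\kappa,\bD^+_\kappa)$ for the cohomology of the Selmer complex over $\Q$
(see Section~\ref{subsection heights}).

\begin{theoremII}
Keep the hypotheses of Theorem~I and assume that $p$ is odd. There is a finite
set $\Sigma\subset\CW$ such that, for all $\kappa\notin\Sigma$,

i) $H^1(V_\kappa,\bD^+_\kappa)$ has dimension $1$ if $\kappa$ is a zero of
$L_p(f,\alpha)$, and vanishes otherwise;

ii) the cyclotomic height pairing
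\[
H^1(V_\kappa,\bD^+_\kappa)\times H^1(V_\kappa^*(1),(\bD^+_\kappa)^\perp)
\rightarrow E(\kappa)
\]
is non-degenerate, and $\Gamma$ acts semisimply on the stalk at $\kappa$ of the
Selmer module $H^2_{\Iw}(V,\bD^+)$.
\end{theoremII}

\subsection{The local theorem}
\subsubsection{}
Let now $V$ be any $E$-linear representation of $G_{\Qp}$ of dimension $d$, and
let $\bD$ be its $(\Ph,\Gamma)$-module over the Robba ring $\CR$.

\begin{definition}
A positive refinement of $V$ is a pair $(\alpha,\lambda)$, where $\alpha\in E^*$
satisfies $h=v(\alpha)>0$, and $\lambda:\bD\rightarrow\CR$ is a surjective
$\CR$-linear and $\Gamma$-equivariant map such that
$\Ph\circ\lambda=\alpha\,\lambda\circ\Ph$.
\end{definition}

A positive refinement attaches to each $z\in H^1_{\Iw}(\Qp,V)$ an analytic
function $L_z$ on $\CW$, its Perrin-Riou logarithm (see \ref{def L}). Put
$H_0=\Gal(\overline{\Q}_p/\Qp^{\mathrm{ab}})$. The next theorem is proved in
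Section~\ref{section local}. It does not require $V$ to be de Rham.

\begin{theoremIII}
Let $(\alpha,\lambda)$ be a positive refinement of $V$. Assume that $d=2$, or
that $V|_{H_0}$ is absolutely irreducible. Let $z\in H^1_{\Iw}(\Qp,V)$, let $L$
be the restriction of $L_z$ to a disc of $\CW$, and assume that $L\neq 0$. Then

i) $Z_L(s)\asymp 1/s$;

ii) all but finitely many zeros of $L$ have multiplicity at most $d-1$.
\end{theoremIII}

\subsubsection{}
The idea of the proof is as follows. Near the boundary of the disc we write
$L=\Lambda_0y$, where $y$ is a column of bounded functions and the row
$\Lambda_0$ does not depend on $z$. This row is the first term of a sequence
satisfying
\[
\Ph(\Lambda_{n+1})=\alpha\Lambda_nP_n,
\]
where the matrices $P_n$ converge to the Frobenius matrix of $\bD$. These
equations show that $\Lambda_0(x)$ is large at every point $x$ near the
boundary. They also define a connection $\nabla$ such that the $i$-th derivative
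of $L$ is approximately $\Lambda_0\nabla^iy$. A zero of multiplicity at least $d$
near the boundary therefore forces $y,\nabla y,\ldots,\nabla^{d-1}y$ to be
linearly dependent. Finally, we show that $\nabla$-stable subspaces give
$H_0$-stable subspaces of $V$.

\subsection{The organization of this paper}
Section~\ref{section prelim} fixes notation. The matrices $P_n$ and the rows
$\Lambda_n$ are constructed in Section~\ref{section Mellin}, and the connection
is studied in Section~\ref{section connection}. Theorem~III is proved in
Section~\ref{section local}, and Theorems~I and II in
Section~\ref{section global}.

\subsection{Remarks}
1) The method does not determine the finite exceptional set. In particular, it
proves nothing about the height at the trivial character, nor about Greenberg's
conjecture in slope zero. Some exceptions are unavoidable in Theorem~I, since
elliptic curves of rank at least two give multiple zeros at the trivial
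character.

2) The operators $\tau_n$ of Section~\ref{section Mellin} go back to
Cherbonnier and Colmez \cite{CC1}. Lemma~\ref{lemma tau} is a version, uniform in
$n$, of the argument that describes $\bD^{\psi=0}$ in \cite{Cz10}, Chapter~V, and
\cite{KPX}, Section~3.1. For crystalline representations, factorizations of the
shape $L=\Lambda_0y$ are due to Pollack \cite{Pol}, Sprung \cite{Sp} and
Lei--Loeffler--Zerbes \cite{LLZ}. The definition of $\nabla$ is modelled on
Fontaine's connection on an \'etale $\Ph$-module \cite{Fo}, and the first step in
the proof of Proposition~\ref{prop stable} is a form of Cartier descent.

\section{$(\Ph,\Gamma)$-modules and refinements}\label{section prelim}

\subsection{Rings of Laurent series}
\subsubsection{}
For a Laurent series $g=\sum a_iX^i$ over $E$ and $s\geqslant 0$, put
\[
w_s(g)=\inf_i\,(v(a_i)+is),\qquad |g|_s=p^{-w_s(g)}.
\]
The valuation of a vector or a matrix is the least valuation of its entries.
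The letter $r$ denotes a rational number with $0<r<1/(p-1)$.

Let $\CR^r$ be the ring of series converging on $0<v(X)\leqslant r$, and let
$A^r\subset\CR^r$ be the subring of series with coefficients in $\CO$. Put
$\CR=\bigcup\CR^r$ and $A^\dagger=\bigcup A^r$, and let $\CR^+\subset\CR$ be the
subring of power series. The $\varpi$-adic completion $A$ of $A^\dagger$ is a
discrete valuation ring with valuation $w_0$. These rings carry the usual
operators $\Ph$, $\psi$ and $\g\in\Gamma$, with
\[
\Ph(X)=(1+X)^p-1,\qquad \g(X)=(1+X)^\g-1.
\]
We put $t=\log(1+X)$ and $\partial=(1+X)\,d/dX$, so that
$\partial\Ph=p\,\Ph\partial$.

\subsubsection{}
We will use three elementary facts.

{\bf R1)} The ring $A^r$ is complete for $w_r$, and
$w_s(g)\geqslant(s/r)\,w_r(g)$ for $g\in A^r$ and $0<s\leqslant r$.

{\bf R2)} The ring $A^\dagger[1/p]$ is a field. For each nonzero element $g$ of
it there is $l\in\Z$ such that $v(g(x))=w_s(g)=w_0(g)+ls$ whenever $s=v(x)>0$ is
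small enough.

{\bf R3)} If $g\in\CR^r$ and $0<s=v(x)\leqslant r$, then $|g(x)|\leqslant|g|_s$
and $w_s(\partial g)\geqslant w_s(g)-s$. If $s\leqslant r/p$, then
$v((1+x)^p-1)=ps$ and $w_s(\Ph g)=w_{ps}(g)$.

\subsection{The function $L_z$}
\subsubsection{}\label{basis}
Until the end of Section~\ref{section local}, $V$ is a representation of
$G_{\Qp}$ of dimension $d$ with a positive refinement $(\alpha,\lambda)$. Choose
a stable lattice $T\subset V$. By \cite{CC1}, the overconvergent
$(\Ph,\Gamma)$-module $\bD^\dagger$ of $T$ is free of rank $d$ over $A^\dagger$,
and $\bD=\CR\otimes_{A^\dagger}\bD^\dagger$. Fix a basis $e=(e_1,\ldots,e_d)$ of
$\bD^\dagger$ and write
\[
\Ph(e)=eP,\qquad \g(e)=eM_\g,\qquad \Lambda=(\lambda(e_1),\ldots,\lambda(e_d)).
\]
For $r$ small enough, we have $P,M_\g\in\GL_d(A^r)$ and
$w_r(M_\g-1)\to\infty$ as $\g\to 1$, and the entries of $\Lambda$ generate the
unit ideal of $\CR^r$. We identify $\bD$ with the module of columns $\CR^d$.

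\subsubsection{}\label{def L}
Recall that $H^1_{\Iw}(\Qp,V)=\bD^\dagger[1/p]^{\psi=1}$ (see \cite{CC2}). If $z$
lies in this space, then $\psi(\lambda z)=\alpha^{-1}\lambda z$. The operator
$\psi$ preserves the $p$-adically separated lattice $A^\dagger/\CO[[X]]$ in
$\CR/\CR^+$, so it has no eigenvalue of negative valuation on $\CR/\CR^+$. Hence
\begin{equation}\label{eq positive}
\CR^{\psi=\alpha^{-1}}\subset\CR^+ .
\end{equation}
Thus $\lambda z=\int_{\Zp}(1+X)^a\,d\mu_z(a)$ for a unique distribution $\mu_z$,
and we put
\[
L_z(\kappa)=\int_{\Zp^*}\kappa\,d\mu_z .
\]
The restriction of $\mu_z$ to $\Zp^*$ has Amice transform
$(1-\Ph\psi)\lambda z=\lambda((1-\Ph)z)$.

\section{The Mellin transform}\label{section Mellin}

\subsection{The operators $\tau_n$}
\subsubsection{}
Put $u_n=(\exp(qp^n)-1)/(qp^n)$, so that $u_n\to 1$ in $\Zp$. On $\bD$ and on
$\CR$, define
\[
\iota_n(x)=(1+X)\,\Ph^{n+c}(x),\qquad \tau_n(x)=(1+X)^{u_n}\g_n(x)-x .
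\]
Then
\begin{equation}\label{eq iota}
(\g_n-1)\circ\iota_n=\iota_n\circ\tau_n,\qquad
\Ph\circ\tau_{n+1}=\bigl((1+\tau_n)^p-1\bigr)\circ\Ph .
\end{equation}
The first identity is immediate. It implies the second, because
$\iota_{n+1}=\iota_n\circ\Ph$, $\g_{n+1}=\g_n^p$, and $\iota_n$ is injective.

\begin{lemma}\label{lemma tau}
There are positive numbers $b_n\to\infty$ such that the following hold for all
large $n$.

i) The operator $\tau_n$ is invertible on $\bD$. For $g=\sum a_iX^i\in\CR$ and
$x\in\bD$, the series $g(\tau_n)x=\sum a_i\tau_n^ix$ converges. This defines a
second $\CR$-module structure on $\bD$.

ii) The map
\[
I_n:\CR^d\rightarrow\bD=\CR^d,\qquad (g_j)\mapsto\sum_j g_j(\tau_n)e_j,
\]
is bijective. For each $r'\leqslant r$, the maps $I_n^{\pm1}$ preserve
$(\CR^{r'})^d$ and $(A^{r'})^d$, and
\begin{equation}\label{eq In}
w_s(I_n^{\pm1}x-x)\geqslant w_s(x)+b_ns,\qquad
x\in(\CR^{r'})^d,\quad 0<s\leqslant r'.
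\end{equation}
\end{lemma}

\begin{proof}
The elements $\g_n(X)/X-1$ and $(1+X)^{u_n}-(1+X)$ and the entries of
$M_{\g_n}-1$ belong to $A^r$ and tend to zero for $w_r$. By {\bf R1)}, there are
$b_n\to\infty$ such that all of them satisfy $w_s\geqslant(b_n+1)s$ for
$0<s\leqslant r$. Since $\g_n(X)/X$ is a unit of $\Zp[[X]]$, the same bound holds
for $\g_n(X^i)/X^i-1$, for every $i\in\Z$. From
\[
\tau_n-X=(1+X)^{u_n}(\g_n-1)+\bigl((1+X)^{u_n}-(1+X)\bigr)
\]
we obtain $\tau_n=X(1+\delta_n)$, where the operator $\delta_n$ raises each $w_s$
by at least $b_ns$.

Suppose that $b_n>0$. Then the geometric series inverts $1+\delta_n$, and
\[
w_s(\tau_n^ix-X^ix)\geqslant w_s(x)+is+b_ns,\qquad i\in\Z.
\]
This proves i) and the estimate (\ref{eq In}) for $I_n$. A second geometric
series inverts $I_n$ and gives the estimate for $I_n^{-1}$. Finally,
$(A^{r'})^d$ is closed in $(\CR^{r'})^d$ and is stable under $X^{\pm1}$ and
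$\delta_n$. It is therefore stable under $\tau_n^{\pm1}$ and $I_n^{\pm1}$.
\end{proof}

\subsubsection{}\label{rank one}
The proof uses only the action of an open subgroup of $\Gamma$. It therefore
applies also to $\CR$ with the basis $1$, in which case we write
$J_n(g)=g(\tau_n)1$ in place of $I_n(g)$. It applies as well to $\CR e'$,
whenever $e'$ is part of a basis of $\bD^\dagger$ and $A^\dagger e'$ is stable
under an open subgroup of $\Gamma$.

If $F\in\CR^+$, then (\ref{eq iota}) and continuity give
\begin{equation}\label{eq Mellin}
F(\g_n-1)(1+X)=\iota_n(J_nF).
\end{equation}
The left-hand side is the Amice transform of the distribution $\mu$ on
$\Gamma_n$ defined by $\int\kappa\,d\mu=F(\kappa(\g_n)-1)$. On $\CR^+$ we have
$\log\g_n=qp^nt\partial$ and $\prod_{j=0}^{l-1}(t\partial-j)=t^l\partial^l$.
Since $\iota_n(t^l)=(qp^nt)^l(1+X)$, formula (\ref{eq Mellin}) gives
\begin{equation}\label{eq tl}
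J_n^{-1}(t^l)=\prod_{j=0}^{l-1}(t-jqp^n),\qquad l\geqslant 0.
\end{equation}

\subsection{The matrices $P_n$ and the rows $\Lambda_n$}
\subsubsection{}
For large $n$, let $P_n\in M_d(A^r)$ be the matrix with columns
$I_n^{-1}(\Ph e_j)$, and let $\Lambda_n$ be the row with entries
$J_n^{-1}(\lambda e_j)$. By continuity, $\lambda$ commutes with $g(\tau_n)$, and
(\ref{eq iota}) gives $\Ph\circ g(\tau_{n+1})=(\Ph g)(\tau_n)\circ\Ph$. Hence
\begin{equation}\label{eq dictionary}
\lambda(I_nx)=J_n(\Lambda_nx),\qquad \Ph(I_{n+1}x)=I_n(P_n\Ph(x)),
\qquad x\in\CR^d,
\end{equation}
and $\Ph\circ J_{n+1}=J_n\circ\Ph$. The relation
$\Ph(\lambda e_j)=\alpha\lambda(\Ph e_j)$ now reads
\begin{equation}\label{eq system}
\Ph(\Lambda_{n+1})=\alpha\Lambda_nP_n .
\end{equation}

By (\ref{eq In}), $P_n\to P$ for $w_r$, and $\Lambda_n\to\Lambda$ uniformly on
closed annuli. Since $A^r$ is complete, we may fix $n_1$ such that all the above
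holds and $P_n\in\GL_d(A^r)$ for $n\geqslant n_1$. Moreover,
$P_n^{-1}\to P^{-1}$. For $n<n_1$ we define, by descending induction,
\[
P_n=1,\qquad \Lambda_n=\alpha^{-1}\Ph(\Lambda_{n+1}).
\]
After decreasing $r$, all $\Lambda_n$ have entries in $\CR^r$, and
(\ref{eq system}) holds over $\CR^{r/p}$ for every $n\geqslant 0$. Put
\[
Q_n=P_0\,\Ph(P_1)\cdots\Ph^{n-1}(P_{n-1})\in\GL_d(A^\dagger).
\]
Then
\begin{equation}\label{eq iterate}
\Ph^n(\Lambda_n)=\alpha^n\Lambda_0Q_n .
\end{equation}

\begin{proposition}\label{prop factor}
Let $L$ be the restriction of $L_z$ to a disc of $\CW$. Then $L=\Lambda_0y$ in
$\CR$ for some $y\in A^\dagger[1/p]^d$.
\end{proposition}

\begin{proof}
Take $n=n_1$, and let $\sigma$ run over a set of representatives of
$\Gamma/\Gamma_n$. Since $\psi$ kills $(1-\Ph)z$, Lemma~\ref{lemma tau} allows us
to write
\[
(1-\Ph)z=\sum_\sigma\sigma\,\iota_n(I_ny_\sigma),\qquad
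y_\sigma\in A^\dagger[1/p]^d.
\]
Applying $\lambda$, we get
\[
\lambda((1-\Ph)z)=\sum_\sigma\sigma\,\iota_n(J_nF_\sigma),\qquad
F_\sigma=\alpha^{-n-c}\Lambda_ny_\sigma .
\]
The sum $\CR^{\psi=0}=\bigoplus_\sigma\sigma\iota_n(\CR)$ is direct, so the
$\sigma$-th term is the Amice transform of the restriction of $\mu_z$ to
$\sigma\Gamma_n$. By (\ref{eq Mellin}), it follows that $F_\sigma\in\CR^+$ and
\[
\int_{\sigma\Gamma_n}\kappa\,d\mu_z=\kappa(\sigma)\,F_\sigma(\kappa(\g_n)-1).
\]
On our disc, $\kappa(\g_n)-1=\Ph^n(X)$, and $\kappa\mapsto\kappa(\sigma)$ is given
by a series $c_\sigma\in\CO[[X]]$. Since $\Ph^n(\Lambda_n)=\alpha^n\Lambda_0$ for
$n=n_1$, we can take $y=\alpha^{-c}\sum_\sigma c_\sigma\Ph^n(y_\sigma)$.
\end{proof}

The point of the next estimate is that the lower bound holds at every point,
and that the constant does not depend on $m$.

\begin{proposition}\label{prop growth}
There are $C\geqslant 1$ and $s_0>0$ such that
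\[
C^{-1}s^{-h}\leqslant|\Lambda_m(x)|\leqslant|\Lambda_m|_s\leqslant Cs^{-h}
\]
for all $m\geqslant 0$ and all $x$ with $0<s=v(x)\leqslant s_0$.
\end{proposition}

\begin{proof}
The entries of $\Lambda$ generate the unit ideal. Hence, on the annulus
$r/p\leqslant v(x)\leqslant r$, the numbers $|\Lambda(x)|$ and $|\Lambda|_{v(x)}$
lie between two positive constants. By uniform convergence, the same constants
work for $\Lambda_n$ when $n\geqslant n_2$, say.

Put $s_0=r/p^{n_2}$. Given $s\leqslant s_0$, choose $n\geqslant n_2$ with
$r/p<p^ns\leqslant r$. By (\ref{eq system}),
\[
\Ph^n(\Lambda_{m+n})=\alpha^n\Lambda_mR,\qquad
R=P_m\,\Ph(P_{m+1})\cdots\Ph^{n-1}(P_{m+n-1}).
\]
There is $C_1\geqslant 0$ with $w_r(P_i^{\pm1})\geqslant-C_1r$ for all $i$. From
{\bf R1)} and {\bf R3)} we get
\[
w_s(R^{\pm1})\geqslant-C_1(s+ps+\cdots+p^{n-1}s)\geqslant-C_1r .
\]
Thus $|\Lambda_m(x)|$ and $|\Lambda_m|_s$ agree with $|\alpha|^{-n}=p^{nh}$ up to
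factors bounded independently of $m$ and $x$. It remains to note that
$r/(ps)<p^n\leqslant r/s$.
\end{proof}

\section{The connection $\nabla$}\label{section connection}

\subsection{The Wronskian estimate}
\subsubsection{}
Define operators $\nabla_n=Q_n\circ\partial\circ Q_n^{-1}$ on $A^d$. They preserve
$(A^\dagger)^d$. The difference $\nabla_{n+1}-\nabla_n$ is multiplication by the
matrix
\[
p^nQ_n\,\Ph^n\bigl(P_n\,\partial(P_n^{-1})\bigr)\,Q_n^{-1}\in p^nM_d(A).
\]
Therefore the $\nabla_n$ converge to an operator $\nabla$ on $A^d$, and
\[
\nabla\equiv\nabla_n\pmod{p^n},\qquad \nabla(gx)=\partial(g)x+g\nabla x .
\]
The operator $\nabla$ need not preserve $(A^\dagger)^d$. For this reason the
analytic estimates below are made with one fixed $\nabla_n$.

\begin{proposition}\label{prop Wronskian}
Let $y\in(A^\dagger)^d$ and $L=\Lambda_0y$. Assume that
\[
W=\det(y,\nabla y,\ldots,\nabla^{d-1}y)\neq 0 .
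\]
Then there is $c_0>0$ such that
\[
\max_{0\leqslant i<d}|\partial^iL(x)|\geqslant c_0\,v(x)^{-h}
\]
whenever $v(x)>0$ is small enough.
\end{proposition}

\begin{proof}
Put $\rho=|W|_0$ and fix $n$ with $p^{-n}<\rho/(4C^2)$. The matrix
\[
Y=(y,\nabla_ny,\ldots,\nabla_n^{d-1}y)\in M_d(A^\dagger)
\]
satisfies $\det Y\equiv W\pmod{p^n}$, so $|\det Y|_0=\rho$. Let $s=v(x)$ tend to
zero. By {\bf R2)}, $|\det Y(x)|\to\rho$, and the adjugate of $Y(x)$ has norm at
most $1+o(1)$. Proposition~\ref{prop growth} then gives, for small $s$,
\begin{equation}\label{eq main term}
\max_{0\leqslant i<d}|(\Lambda_0\nabla_n^iy)(x)|=|\Lambda_0(x)Y(x)|
\geqslant\frac{\rho}{2C}\,s^{-h}.
\end{equation}

By (\ref{eq iterate}), we have $L=\alpha^{-n}\Ph^n(\Lambda_n)\,Q_n^{-1}y$. The
Leibniz rule gives
\[
\partial^iL-\Lambda_0\nabla_n^iy=\sum_{j=1}^i\binom ij p^{nj}\,
\alpha^{-n}\Ph^n(\partial^j\Lambda_n)\,\partial^{i-j}(Q_n^{-1}y).
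\]
The last factor belongs to $(A^\dagger)^d$, so its norm $|\cdot|_s$ is at most
$1+o(1)$. By {\bf R3)} and Proposition~\ref{prop growth},
\[
|\alpha^{-n}\Ph^n(\partial^j\Lambda_n)|_s
\leqslant p^{nh}\,p^{jp^ns}\,C(p^ns)^{-h}=(1+o(1))\,Cs^{-h}.
\]
Hence, for small $s$,
\[
|\partial^iL-\Lambda_0\nabla_n^iy|_s\leqslant 2Cp^{-n}s^{-h}
<\frac{\rho}{2C}\,s^{-h}.
\]
Together with (\ref{eq main term}), this proves the proposition with
$c_0=\rho/(2C)$.
\end{proof}

\subsection{Stable submodules}
\subsubsection{}\label{Fontaine}
Let $k_E$ be the residue field of $E$, and write $\#k_E=p^{f_0}$. Let $\bA$ be
Fontaine's complete discrete valuation ring with uniformizer $p$ and residue
field $\mathbf F_p((X))^{\mathrm{sep}}$. Fix an embedding of $k_E$ in
$\overline{\mathbf F}_p$ and put
\[
\bA_E=\CO\otimes_{W(k_E)}\bA,\qquad
\breve\CO=\CO\otimes_{W(k_E)}W(\overline{\mathbf F}_p).
\]
The ring $\bA_E$ is a complete discrete valuation ring with uniformizer $\varpi$,
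and it contains $A$ and $\breve\CO$. It carries $\CO$-linear actions of
$\Ph^{f_0}$ and $H_0$, and $H_0$ fixes $\breve\CO$. By \cite{Fo}, there is an
isomorphism
\[
\bA_E\otimes_{A^\dagger}\bD^\dagger\simeq\bA_E\otimes_\CO T
\]
compatible with $\Ph^{f_0}$ and $H_0$. Fix a basis of $T$, and let
$\Omega\in\GL_d(\bA_E)$ be the matrix of this isomorphism. Then
\begin{equation}\label{eq Omega}
\Ph^n(\Omega)=\Omega\,P\,\Ph(P)\cdots\Ph^{n-1}(P)\qquad\text{if $f_0\mid n$.}
\end{equation}
For every $l\geqslant 1$ we also have
\begin{equation}\label{eq perfect}
\bigcap_{f_0\mid n}\Ph^n(\bA_E/\varpi^l)=\breve\CO/\varpi^l .
\end{equation}
Indeed, an element of a finite separable extension of $\mathbf F_p((X))$ which is
a $p^n$-th power in the separable closure is already a $p^n$-th power in that
extension. If this holds for all $n$, the element is a constant. This is the
case $l=1$, and the general case follows by induction on $l$.

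\begin{proposition}\label{prop stable}
Let $\CN^{(1)},\ldots,\CN^{(m)}$ be direct summands of $A^d$ stable under
$\nabla$. Then there is an isomorphism $B:\bA_E^d\rightarrow\bA_E\otimes_\CO T$
such that each $B(\bA_E\CN^{(i)})$ is stable under the $\bA_E$-linear action of
$H_0$ through $T$.
\end{proposition}

\begin{proof}
The conditions on $B$ form a finite system of polynomial equations over $\bA_E$
in the entries of $B$ and $B^{-1}$, because the image of $H_0$ spans a finitely
generated submodule of $\End(T)$. By M.~Greenberg's theorem \cite{GrM}, such a
system over a complete discrete valuation ring is solvable as soon as it is
solvable modulo every power of the uniformizer. We fix $l$ and solve it modulo
$\varpi^l$. Let $\CN$ be any one of the $\CN^{(i)}$.

\emph{Step 1. For each $n$, there is a direct summand $\CN_n$ of $A^d$ such that
$\CN$ is spanned by $Q_n\Ph^n(\CN_n)$.}

Let $\nabla'$ be the connection attached to the shifted sequence
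$P_1,P_2,\ldots$ We have
\[
A^d=\bigoplus_{a=0}^{p-1}(1+X)^aP_0\,\Ph(A^d),
\]
and the definitions give
\[
\nabla\bigl((1+X)^aP_0\Ph(x)\bigr)=(1+X)^aP_0\,\Ph\bigl((a+p\nabla')x\bigr).
\]
As $j\to\infty$, the operators $1-\nabla^{(p-1)p^j}$ therefore converge
$p$-adically to the projection onto the summand $a=0$. Thus $\CN$ is stable under
this projection, and also under multiplication by $(1+X)^{-a}$. It follows that
$\CN$ is spanned by $P_0\Ph(\CN_1)$, where
\[
\CN_1=\{x\in A^d\mid P_0\Ph(x)\in\CN\}.
\]
The submodule $\CN_1$ is saturated and stable under $p\nabla'$, hence under
$\nabla'$. The claim follows by induction.

\emph{Step 2. There are matrices $U_n\in\GL_d(A/\varpi^l)$, independent of $\CN$,
such that $U_nP=P_n\Ph(U_{n+1})$ for all $n\geqslant 0$.}

Put $\mathcal M=M_d((\CO/\varpi^l)[[X]])$. Convergence for $w_r$ implies that
$P_n\to P$ in the $X$-adic topology modulo $\varpi^l$. Choose $a\geqslant 0$ such
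that $P^{-1}$ and all $P_n$ lie in $X^{-a}\mathcal M$. If $b$ is a positive
multiple of $p^l$, then $\Ph(X^b)\equiv X^{pb}\pmod{\varpi^l}$. Fix such a $b$ with
$pb-2a\geqslant b+p^l$, and choose $n_3$ such that
$P_nP^{-1}\in 1+X^b\mathcal M$ for $n\geqslant n_3$. The map
\[
(U_n)_{n\geqslant n_3}\mapsto\bigl(P_n\Ph(U_{n+1})P^{-1}\bigr)_{n\geqslant n_3}
\]
preserves the set of sequences in $1+X^b\mathcal M$. If $b'\geqslant b$ is a
multiple of $p^l$, it sends sequences congruent modulo $X^{b'}$ to sequences
congruent modulo $X^{b'+p^l}$. It therefore has a fixed point. We define $U_n$
for $n<n_3$ by the required relation.

\emph{Step 3. The matrix $B=\Omega U_0^{-1}$ is a solution modulo $\varpi^l$.}

Step 2 gives $U_0P\,\Ph(P)\cdots\Ph^{n-1}(P)=Q_n\Ph^n(U_n)$. By (\ref{eq Omega}),
\[
BQ_n=\Ph^n(\Omega U_n^{-1})\qquad\text{if $f_0\mid n$.}
\]
Let $\mathcal L$ be the direct summand of $(\bA_E/\varpi^l)^d$ spanned by
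$B\CN$. By Step 1, for every $n$ divisible by $f_0$ it has a basis with
coordinates in the local ring $\Ph^n(\bA_E/\varpi^l)$. Write $\mathcal L$ as the
graph of a linear map over a suitable set of coordinates. The coefficients of
this map lie in all these local rings, hence in $\breve\CO/\varpi^l$ by
(\ref{eq perfect}).

Consequently $\mathcal L$ is stable under $\sigma\otimes 1$ for all
$\sigma\in H_0$. It is also stable under $\sigma\otimes\sigma$, because it is
spanned by the vectors of $\Omega(U_0^{-1}\CN)$, which belong to
$\bD^\dagger/\varpi^l$. Thus it is stable under $1\otimes\sigma$.
\end{proof}

\section{Zeros I: the local theorem}\label{section local}

\subsection{The case of nonzero Wronskian}
\subsubsection{}\label{Jensen}
Let $L$ be as in Theorem~III. We may enlarge $E$ and multiply $z$ by a scalar. By
Proposition~\ref{prop factor}, we can therefore assume that $L=\Lambda_0y$ with
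$0\neq y\in(A^\dagger)^d$.

To prove part i) of the theorem, it is enough to show that
\begin{equation}\label{eq order}
|L|_s\asymp s^{-h}.
\end{equation}
Indeed, the theory of Newton polygons and (\ref{eq order}) give, for small
$s<s'$,
\[
\int_s^{s'}Z_L(u)\,du=w_{s'}(L)-w_s(L)=h\,\frac{\log(s'/s)}{\log p}+O(1).
\]
The function $Z_L$ is non-increasing. Integrating over $[s/2,s]$, we get
$Z_L(s)=O(1/s)$. Integrating over $[s,Ks]$ for a large constant $K$, and using
$h>0$, we get $Z_L(s)\geqslant 1/(Ks)$.

\subsubsection{}\label{cyclic}
Assume that $W=\det(y,\nabla y,\ldots,\nabla^{d-1}y)\neq 0$. By
Proposition~\ref{prop Wronskian}, there is $s_1>0$ such that $L$ has no zero of
multiplicity at least $d$ with $v(x)<s_1$. There are only finitely many zeros
with $v(x)\geqslant s_1$, and part ii) follows. The upper bound in
(\ref{eq order}) follows from Proposition~\ref{prop growth}. The lower bound
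follows from Proposition~\ref{prop Wronskian} and the inequality
$|\partial^iL|_s\leqslant p^{is}|L|_s$.

If $W=0$, the vectors $\nabla^iy$ span a nonzero proper $\nabla$-stable subspace
of $A[1/p]^d$. Applying Proposition~\ref{prop stable} to its intersection with
$A^d$, we see that $V|_{H_0}$ is not absolutely irreducible. Theorem~III is thus
proved when $V|_{H_0}$ is absolutely irreducible.

\subsection{The remaining case in dimension two}
\subsubsection{}
We now assume that $d=2$ and $W=0$, so that $y$ spans a $\nabla$-stable line. We
will find all such lines and compute $L$ on each of them.

\begin{lemma}\label{lemma scalar}
The group $H_0$ does not act on $V$ by scalars.
\end{lemma}

\begin{proof}
Suppose that it does. Then $H=\Gal(\overline{\Q}_p/\Qp(\mu_{p^\infty}))$ acts on
$\End(V)$ through its unramified quotient. Therefore
\[
\End_\CR(\bD)=\CR\otimes_E\Delta,\qquad
\Delta=\bigl(\widehat{\Qp^{\mathrm{ur}}}\otimes_{\Qp}\End(V)\bigr)^H,
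\]
and $\Ph$ acts on $\Delta$ as an automorphism of an $\CO$-lattice.

Let $\omega$ be a basis of $\wedge^2\bD$ with $\Ph(\omega)=u\omega$,
$u\in\CO^*$. Define $x_0\in\bD$ by $x_0\wedge x=\lambda(x)\omega$ for all
$x\in\bD$. Then $\Ph(x_0)=\alpha ux_0$. The endomorphism
$\nu:x\mapsto\lambda(x)x_0$ satisfies $\Ph(\nu)=\alpha^2u\nu$, and its coordinates
generate the unit ideal of $\CR$ because $\lambda$ is surjective.

Let $\partial$ act on $\CR\otimes\Delta$ through the first factor. For $i>2h$, the
element $\nu'=\partial^i\nu$ satisfies $\Ph(\nu')=p^{-i}\alpha^2u\nu'$. Hence
$w_s(\nu')=w_{ps}(\nu')+i-2h$ for small $s$, in a basis of the lattice. So
$w_s(\nu')\to+\infty$ as $s\to 0$, which forces $\nu'=0$. Thus
$\nu\in E[t]\otimes\Delta$. Comparing the valuations of the eigenvalues of $\Ph$,
we find that $2h$ is an integer and $\nu\in t^{2h}\Delta$. This is impossible,
since $h>0$ and $t$ is not a unit of $\CR$.
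\end{proof}

\subsubsection{}
By Lemma~\ref{lemma scalar}, the number $m$ of $H_0$-stable lines in $V$ over an
algebraically closed extension of $E$ is at most $2$, and these lines are
defined over a finite extension. We assume that $E$ was taken large enough for
them to be defined over $E$. Since $W=0$, we have $m\geqslant 1$ by \ref{cyclic}.

\begin{lemma}\label{lemma lines}
If $E$ is large enough, then $\bD^\dagger$ has $m$ distinct direct summands
$A^\dagger e_i'$ of rank one which are permuted by $\Ph$ and are stable under an
open subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
If $m=1$, the stable line $V_1$ is stable under $G_{\Qp}$, and we take the
$(\Ph,\Gamma)$-module of $T\cap V_1$.

Let $m=2$. Every character of $G_{\Qp}$ is trivial on $H_0$, so
Lemma~\ref{lemma scalar} shows that $G_{\Qp}$ interchanges the two lines. Hence
$V$ is absolutely irreducible, and $V\simeq V\otimes\eta$ for a nontrivial
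quadratic character $\eta$, which we view as a character of $\Qp^*$. This gives
a linear automorphism $j$ of $\bD^\dagger[1/p]$ with
\[
j\Ph=\eta(p)\,\Ph j,\qquad j\g=\eta(\g)\,\g j\quad(\g\in\Gamma).
\]
By Schur's lemma $j^2\in E^*$. After enlarging $E$ and rescaling, we have
$j^2=1$, and $j\neq\pm1$ because $\eta\neq 1$. The intersections of the two
eigenlines of $j$ with $\bD^\dagger$ have the required properties.
\end{proof}

\subsubsection{}
For large $n$, put $x_{n,i}=I_n^{-1}(e_i')$. These are primitive vectors of
$(A^\dagger)^2$, since $I_n$ is an $\CO$-linear automorphism of this lattice. By
Lemma~\ref{lemma tau} applied to $\CR e_i'$ (see \ref{rank one}),
\begin{equation}\label{eq lines}
I_n(A^\dagger x_{n,i})=A^\dagger e_i',\qquad I_n(\CR x_{n,i})=\CR e_i'.
\end{equation}
If $\Ph(e_i')\in A^\dagger e'_{i'}$, then (\ref{eq dictionary}) shows that
$P_n\Ph(x_{n+1,i})$ is a unit multiple of $x_{n,i'}$. Therefore the set formed by
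the $m$ distinct direct summands
\[
A\cdot Q_n\Ph^n(x_{n,i})\subset A^2,\qquad 1\leqslant i\leqslant m,
\]
does not depend on $n$. We have
$\nabla_n(Q_n\Ph^n(x_{n,i}))\equiv 0\pmod{p^n}$ for all large $n$, so each of these
summands is stable under $\nabla$.

By Proposition~\ref{prop stable}, there are at most $m$ stable lines, so we have
found them all. Fix a large $n$. Then $y=g_0\,Q_n\Ph^n(x_{n,i})$ for some $i$ and
some nonzero $g_0\in A^\dagger[1/p]$. Put $g=\lambda(e_i')$. From
(\ref{eq iterate}) and (\ref{eq dictionary}) we obtain
\begin{equation}\label{eq horizontal}
L=g_0\,\alpha^{-n}\,\Ph^n(J_n^{-1}g).
\end{equation}
In particular $g\neq 0$.

\subsubsection{}
We can now finish the proof of Theorem~III. We have $\Ph^2(e_i')=ue_i'$ for a unit
$u$ of $A^\dagger$, whence
\begin{equation}\label{eq g}
\Ph^2(g)=\alpha^2ug .
\end{equation}
By {\bf R2)} and {\bf R3)}, this gives $w_s(g)=w_{p^2s}(g)-2h+O(s)$, and so
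$|g|_s\asymp s^{-h}$. The map $J_n$ preserves the $w_s$ by (\ref{eq In}). Hence
(\ref{eq horizontal}) implies (\ref{eq order}), and part i) follows.

Near the boundary, the set of zeros of $g$ is stable under
$x\mapsto(1+x)^{\g_n}-1$. This map preserves $v(x)$, and $g$ has finitely many
zeros of each valuation. Thus $1+x$ is a root of unity for each such zero $x$.
By (\ref{eq g}), $g$ has the same order at $x$ and at $(1+x)^{p^2}-1$, so these
orders are bounded. It follows that $t^l\in\CR g=\lambda(\CR e_i')$ for some $l$.

By (\ref{eq lines}) and (\ref{eq dictionary}), $J_n^{-1}g$ divides $J_n^{-1}(t^l)$
in $\CR$. Now (\ref{eq tl}) and (\ref{eq horizontal}) show that $L$ divides
\[
\prod_{j=0}^{l-1}(t-jq)
\]
in $\CR$. This product has only simple zeros, because $\partial t=1$ and its
factors have no zero in common. Therefore all zeros of $L$ near the boundary are
simple. Theorem~III is proved. \qed

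\section{Zeros II: modular forms and heights}\label{section global}

\subsection{Proof of Theorem I}\label{subsection forms}
\subsubsection{}
Let $(f,\alpha)$ be as in \ref{setting}, with $h>0$, and put $V=V_f^*$. By
local-global compatibility \cite{Sa}, the space $\bD_{\mathrm{cris}}(V_f)$ contains
a vector $\xi\neq 0$ with $\Ph(\xi)=\alpha\xi$. The Hodge filtration has jumps $0$
and $k-1$. Hence pairing with $\xi$ defines a $\Gamma$-equivariant map
$\lambda:\bD\rightarrow\CR$ with $\Ph\circ\lambda=\alpha\,\lambda\circ\Ph$.

The image of $\lambda$ is $t^j\CR$, where $j\in\{0,k-1\}$ is the largest integer
with $\xi\in\mathrm{Fil}^j$ (compare \cite{BC}, Section~2.4). If $j=k-1$, weak
admissibility implies that $h=k-1$ and that $V_f|_{G_{\Qp}}$ is a sum of two
characters, which we have excluded. Thus $(\alpha,\lambda)$ is a positive
refinement. We put $\bD^+=\ker\lambda$.

\subsubsection{}\label{Kato}
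Let $S$ be the set of primes dividing $Np$. We use the following results of Kato
(\cite{Ka}, Theorems~12.4, 12.5 and 16.6).

{\bf K1)} Over each component of $\CO[[\Gamma]][1/p]$, the module
$H^1_{\Iw}(G_{\Q,S},V)$ has rank one and $H^2_{\Iw}(G_{\Q,S},V)$ is torsion.

{\bf K2)} There is a class $z\in H^1_{\Iw}(G_{\Q,S},V)$ whose localization at $p$
satisfies $L_z=L_p(f,\alpha)$, up to a nonzero constant on each disc of $\CW$.

The translation of {\bf K2)} into the language of $(\Ph,\Gamma)$-modules is
explained in \cite{Cz04}, and for $p\nmid N$ also in \cite{LLZ} and \cite{LZ}. If
$h=k-1$, then {\bf K2)} is the definition of $L_p(f,\alpha)$. In all cases, $L_z$
interpolates nonzero multiples of the values $L(f\otimes\chi,j)$, where
$1\leqslant j\leqslant k-1$ and $\chi$ has large $p$-power conductor.

If $k=2$, all but finitely many of these values are nonzero by Rohrlich's theorem
\cite{Ro}. If $k\geqslant 3$, the values at $j=k-1$ are nonzero by the Euler
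product and \cite{JS}. Hence $L_z$ is nonzero on every disc, and Theorem~I
follows from Theorem~III with $d=2$. \qed

\subsection{Proof of Theorem II}\label{subsection heights}
\subsubsection{}
Assume that $p$ is odd, and let $\CH$ be the ring of analytic functions on $\CW$.
Let $C^\bullet$ be the Selmer complex of the cyclotomic deformation of $V$ over
$\CW$, with the local condition $\bD^+$ at $p$ and the unramified conditions at the
other primes of $S$. Its cohomology is denoted by $H^i_{\Iw}(V,\bD^+)$. By
\cite{Pot} and \cite{KPX}, these are coherent sheaves on $\CW$, and the formation
of $C^\bullet$ commutes with base change. Its fibre at $\kappa$ is the Selmer
complex $\RG(V_\kappa,\bD^+_\kappa)$. By construction, there is a distinguished
triangle
\begin{equation}\label{eq triangle}
C^\bullet\rightarrow\RG_{\Iw}(G_{\Q,S},V)\otimes\CH\rightarrow
\RG_{\Iw}(\bD/\bD^+)\oplus\bigoplus_{\ell\in S,\ \ell\neq p}C^\bullet_\ell ,
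\end{equation}
where $C^\bullet_\ell$ is the cone of the unramified condition at $\ell$.

Let $\mathfrak m_\kappa$ be the ideal of $\kappa$. Tensoring $C^\bullet$ with
\[
0\rightarrow\mathfrak m_\kappa/\mathfrak m_\kappa^2\rightarrow
\CH/\mathfrak m_\kappa^2\rightarrow E(\kappa)\rightarrow 0
\]
and trivializing the first term, we obtain the Bockstein map
\[
\beta_\kappa:H^1(V_\kappa,\bD^+_\kappa)\rightarrow H^2(V_\kappa,\bD^+_\kappa).
\]
The height pairing is $(a,b)\mapsto\beta_\kappa(a)\cup b$ (\cite{Ben},
Section~3.2). Since the coefficients form a field, the cup product
\[
H^2(V_\kappa,\bD^+_\kappa)\times H^1(V^*_\kappa(1),(\bD^+_\kappa)^\perp)
\rightarrow E(\kappa)
\]
is perfect (\cite{Pot}; \cite{Ben}, Section~3.1). Thus the height is
non-degenerate if and only if $\beta_\kappa$ is bijective.

\begin{proposition}\label{prop Selmer}
Locally on the complement of a finite subset of $\CW$, the complex $C^\bullet$ is
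quasi-isomorphic to
\[
\bigl[\,\CO_\CW\xrightarrow{L_p(f,\alpha)}\CO_\CW\,\bigr],
\]
placed in degrees $1$ and $2$.
\end{proposition}

\begin{proof}
A finitely generated torsion $\CO[[\Gamma]]$-module has finite support in $\CW$.
No prime $\ell\neq p$ splits completely in the cyclotomic $\Zp$-extension, so the
cohomology of $C^\bullet_\ell$ comes from such modules. By {\bf K1)} and the
nonvanishing of $L_z$ on every disc, outside a finite set the middle term of
(\ref{eq triangle}) is a free module in degree $1$ with basis $z$.

Through $\lambda$, the complex $\RG_{\Iw}(\bD/\bD^+)$ is
$[\CR\xrightarrow{\alpha\psi-1}\CR]$ in degrees $1$ and $2$, and its $H^2$ is
finite-dimensional (\cite{KPX}, Sections~3.3 and 4.4). By (\ref{eq positive}), we
have a map
\[
1-\alpha^{-1}\Ph:\CR^{\psi=\alpha^{-1}}\rightarrow(\CR^+)^{\psi=0}\simeq\CH ,
\]
which sends $\lambda z$ to $L_z$. Expanding in powers of $t$, we see that its
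kernel has dimension at most one. If $g\in(\CR^+)^{\psi=0}$ vanishes at $X=0$ to
order greater than $h$, then $\sum_{n\geqslant 0}\alpha^{-n}\Ph^n(g)$ converges to
a preimage of $g$. So the cokernel is finite-dimensional too. The proposition now
follows from (\ref{eq triangle}) and {\bf K2)}.
\end{proof}

\subsubsection{}
Let $\Sigma$ be the union of the exceptional set of
Proposition~\ref{prop Selmer} and the set of multiple zeros of $L_p(f,\alpha)$. It
is finite by Theorem~I. Let $\kappa\notin\Sigma$.

If $\kappa$ is not a zero, then $C^\bullet$ is acyclic near $\kappa$. If $\kappa$ is
a zero, then $H^1(V_\kappa,\bD^+_\kappa)$ and $H^2(V_\kappa,\bD^+_\kappa)$ are lines,
and $\beta_\kappa$ is multiplication by a nonzero multiple of the derivative of
$L_p(f,\alpha)$ at $\kappa$. This derivative does not vanish. Hence $\beta_\kappa$
is bijective, and the stalk of $H^2_{\Iw}(V,\bD^+)$ at $\kappa$ is $E(\kappa)$.
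Theorem~II is proved. \qed

\begin{thebibliography}{KPX}

\bibitem[Bel]{Bel} J.~Bella\"iche, \emph{Critical $p$-adic $L$-functions},
Invent. Math. \textbf{189} (2012); arXiv:0912.2925.

\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois
representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem[Ben]{Ben} D.~Benois, \emph{$p$-adic heights and $p$-adic Hodge theory},
arXiv preprint, version of December 2014.

\bibitem[CC1]{CC1} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations
$p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem[CC2]{CC2} F.~Cherbonnier and P.~Colmez, \emph{Th\'eorie d'Iwasawa des
repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. \textbf{12}
(1999).

\bibitem[Cz1]{Cz04} P.~Colmez, \emph{La conjecture de Birch et Swinnerton-Dyer
$p$-adique}, S\'eminaire Bourbaki, Ast\'erisque \textbf{294} (2004).

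\bibitem[Cz2]{Cz10} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et
$(\Ph,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem[Fo]{Fo} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques des corps
locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[GrM]{GrM} M.~J.~Greenberg, \emph{Rational points in Henselian discrete
valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966).

\bibitem[GrR]{GrR} R.~Greenberg, \emph{Iwasawa theory for elliptic curves},
Lecture Notes in Math. \textbf{1716}, Springer, 1999.

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta
functions of $\GL_n$}, Invent. Math. \textbf{38} (1976).

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions
of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of
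arithmetic families of $(\Ph,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27}
(2014); arXiv:1203.5718.

\bibitem[LLZ]{LLZ} A.~Lei, D.~Loeffler and S.~L.~Zerbes, \emph{Wach modules and
Iwasawa theory for modular forms}, Asian J. Math. \textbf{14} (2010).

\bibitem[LZ]{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{Wach modules and critical
slope $p$-adic $L$-functions}, J. Reine Angew. Math. \textbf{679} (2013);
arXiv:1012.0175.

\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic
analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math.
\textbf{84} (1986).

\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque
\textbf{310} (2006).

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Arithm\'etique des courbes elliptiques \`a
r\'eduction supersinguli\`ere en $p$}, Experiment. Math. \textbf{12} (2003);
arXiv:math/0109227.

\bibitem[Pol]{Pol} R.~Pollack, \emph{On the $p$-adic $L$-function of a modular form
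at a supersingular prime}, Duke Math. J. \textbf{118} (2003).

\bibitem[Pot]{Pot} J.~Pottharst, \emph{Analytic families of finite-slope Selmer
groups}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Ro]{Ro} D.~Rohrlich, \emph{$L$-functions and division towers}, Math. Ann.
\textbf{281} (1988).

\bibitem[Sa]{Sa} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent.
Math. \textbf{129} (1997).

\bibitem[Sp]{Sp} F.~Sprung, \emph{On pairs of $p$-adic $L$-functions for weight two
modular forms}, Algebra Number Theory \textbf{11} (2017); arXiv:1601.00010.

\end{thebibliography}
\end{document}
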